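\documentclass{amsart}
\usepackage{amsmath,amssymb,paralist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\dee}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Tr}{\operatorname{Tr}}

\title[The Calder\'on Problem Below One Derivative]{The Calder\'on Problem Below One Derivative:\\Uniqueness Without Continuity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
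We prove that, in every dimension $n\geq 3$ and for every $p>2$, there is an $s<1$ such that uniformly elliptic scalar conductivities in $W^{s,p}$ are determined by their Dirichlet-to-Neumann maps. In view of known counterexamples the condition $p>2$ cannot be weakened. Earlier results with fewer than one derivative required continuity, and did not apply to any $p\leq n$. The proof shows that the data determine a second Born approximation, in the sense of convergence in measure of operators. Its quadratic term diverges, but it can be computed, and it obeys an $L^1$ bound which forces the ratio of two conductivities with the same data to be smoother than either.
\end{abstract}

\section{Introduction}
\subsection{Background}
Let $\Omega\subseteq\R^n$, $n\geq3$, be a bounded Lipschitz domain. By a conductivity we mean a measurable function $\sigma:\Omega\to\R$ which lies between two positive constants. Given $g\in H^{1/2}(\partial\Omega)$, let $u\in H^1(\Omega)$ solve
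\[
\begin{cases}
-\dv(\sigma\nabla u)=0&\text{in }\Omega\\
u=g&\text{on }\partial\Omega,
\end{cases}
\]
and set $\Lambda_\sigma g=\sigma\,\partial u/\partial\nu$. Calder\'on \cite{calderon} asked whether $\Lambda_\sigma$ determines $\sigma$. Sylvester and Uhlmann \cite{su} proved this for smooth conductivities, and much subsequent work has concerned the amount of smoothness that is needed. Haberman and Tataru \cite{ht} treated $C^1$ conductivities by averaging over the parameters of complex geometrical optics solutions. Caro and Rogers \cite{cr} treated Lipschitz conductivities, and Haberman \cite{haberman} reached $W^{1,n}$ for $n=3,4$.

Some smoothness is indispensable: for $n=3$ there are distinct bounded measurable conductivities with the same data \cite{openai}. For conductivities with one derivative, the threshold has been found by Chen, Jiang, Liu and Tao. Uniqueness holds in $W^{1,2}$ \cite{cjlt1}, and fails in $W^{1,r}$ for every $r<2$ \cite{cjlt3}.

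Less is known in the spaces $W^{s,p}$ with $s<1$. In \cite{cjlt2} uniqueness is proved when $s-n/p>\sqrt3-1$, and the range between this condition and the counterexamples is recorded there as open. A later version of that paper reaches the class $C^{0,1/2}$; see also \cite{holder}. All of these results concern H\"older continuous conductivities. To our knowledge, uniqueness has not been available for any pair $(s,p)$ with $s<1$ and $p\leq n$. In this paper we determine for which $p$ a full derivative in $L^p$ can be dispensed with.

\subsection{Our Contribution}
Our main result is the following, in which $W^{s,\infty}=C^{0,s}$.

\begin{theorem}[Uniqueness]\label{thm:main}
For each $n\geq3$ there is $c_n>0$ with the following property. Let $2<p\leq\infty$ and
\[
1-c_n\min\{1,p-2\}^2<s<1 .
\]
If $\sigma_1,\sigma_2\in W^{s,p}(\Omega)$ are conductivities with $\Lambda_{\sigma_1}=\Lambda_{\sigma_2}$, then $\sigma_1=\sigma_2$.
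\end{theorem}

\begin{corollary}\label{cor:iff}
Let $n\geq3$ and $1\leq p\leq\infty$. There exists $s<1$ such that $\sigma\mapsto\Lambda_\sigma$ is injective on the conductivities in $W^{s,p}(\Omega)$ if and only if $p>2$.
\end{corollary}

When $sp<n$ the conductivities in Theorem \ref{thm:main} may be discontinuous on a dense set, and at the same time belong to $W^{1,1}$ on no open set. We do not find the optimal $s$ for a given $p$. The counterexamples rule out $sp<2$, and a gap remains between that range and ours.

We build on the framework of \cite{cjlt1,cjlt2}. From these papers we take the smoothing of $\log\sigma$ before the Liouville substitution, the use of superpositions of harmonic exponentials averaged over directions and radii, the partial inversion of the equation, and the recovery of Fourier coefficients from traces. The plan of first gaining regularity for $\log(\sigma_1/\sigma_2)$, and then deriving a drift equation for it, is that of \cite{cjlt2}. The new steps are as follows:
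\begin{enumerate}[(i)]
\item Without continuity, the perturbation has size one at every scale on some set. We show that this set affects only a small proportion of the modes, so that the data determine the second Born approximation in measure.
\item We upgrade convergence in measure to convergence of traces, by a uniform integrability argument which uses $p>2$.
\item We compute the quadratic term, which is unbounded as the frequency grows, and we bound it in $L^1$. This yields almost two derivatives in $L^1$ for $\log(\sigma_1/\sigma_2)$, and hence more than one derivative in $L^2$.
\end{enumerate}

\subsection{Organisation of the Paper}
Section \ref{sec:forward} constructs solutions for a single conductivity and approximates their response in measure. Section \ref{sec:inverse} compares two conductivities with the same data, and contains the proofs of Theorem \ref{thm:main} and Corollary \ref{cor:iff}. Section \ref{sec:conc} summarises the results and lists some remaining questions.

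\section{The Forward Model}\label{sec:forward}
In subsection \ref{ssec:statement} we reduce to compactly supported perturbations and fix notation, and in subsection \ref{ssec:weak} we rewrite the equation at a given frequency. Subsection \ref{ssec:measure} introduces convergence in measure for operators, together with the averaged estimates that we use. The response is then approximated in subsection \ref{ssec:response}.

\subsection{Problem Statement}\label{ssec:statement}
If $p>3$ then $W^{s,p}(\Omega)\subseteq W^{s',3}(\Omega)$ for all $s'<s$. We may therefore assume that
\[
\eps:=p-2\in(0,1],\qquad \delta:=1-s<c_n\eps^2 .
\]
The letter $c$ denotes positive constants depending only on $n$. We will use finitely many inequalities of the form $\delta\leq c\eps$ or $\delta\leq c\eps^2$, and $c_n$ is chosen so that they all hold. The parameter $T$ is large. Constants implicit in $\lesssim$ may depend on $n,p,s,\Omega$ and the conductivities, but not on $T$ or on the frequency $K$ introduced later. We write $\hat f(k)=\int e^{-ik\cdot x}f\,\dee x$.

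\begin{lemma}\label{lem:extend}
Let $\sigma_1,\sigma_2$ be as in Theorem \ref{thm:main}, and let $B$ be a ball containing $\overline\Omega$. There are real $\phi_1,\phi_2\in L^\infty\cap W^{s,p}(\R^n)$, compactly supported in $B$, such that $e^{2\phi_j}=\sigma_j$ in $\Omega$ and the conductivities $e^{2\phi_j}$ have the same Dirichlet-to-Neumann map on $B$.
\end{lemma}
\begin{proof}
We have $\sigma_j\in H^t(\Omega)$ for some $t>1/2$. For such conductivities on Lipschitz domains, $\Lambda_\sigma$ determines the trace of $\sigma$ almost everywhere; see \cite{brown} and \cite[Theorem 1.1(A)]{pv}. Thus $\frac12\log(\sigma_1/\sigma_2)$ has zero trace. Since $1/p<s<1$, its extension by zero lies in $W^{s,p}(\R^n)$ \cite[Chapter 1]{grisvard}. Extend, truncate and cut off $\frac12\log\sigma_2$ to obtain $\phi_2$, and add this zero extension to obtain $\phi_1$. A solution for $e^{2\phi_1}$ on $B$ becomes a solution for $e^{2\phi_2}$ if it is replaced, in $\Omega$, by the $\sigma_2$-solution with the same trace. The two maps on $B$ therefore agree.
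\end{proof}

In the rest of this section $\phi$ denotes either of the $\phi_j$. It satisfies
\begin{equation}\label{eq:nik}
\|\phi(\cdot+y)-\phi\|_p\lesssim|y|^s .
\end{equation}
Let $\phi^\flat$ and $\phi^\sharp$ be its mollifications at scales $T^{-1}$ and $T^{-2}$, by a fixed smooth, even, non-negative kernel of compact support. Define
\begin{gather*}
\rho=\phi^\sharp-\phi^\flat,\qquad a=e^{2(\phi-\phi^\flat)},\qquad r=a-1,\\
F=a\nabla\phi^\flat,\qquad W=\sqrt a\,|\nabla\phi^\flat|,\qquad
\alpha=|\phi-\phi^\flat|+T^{-1}|\nabla\phi^\flat| .
\end{gather*}
Apart from $a$, these functions are supported in a fixed compact subset of $B$. We have $|r|+(|F|+W)/T\lesssim\alpha$, and (\ref{eq:nik}) gives
\begin{equation}\label{eq:basic}
\alpha+|\rho|\lesssim1,\qquad \|\alpha\|_p+\|\rho\|_p\lesssim T^{-s},\qquad
\|\nabla\phi^\sharp\|_p\lesssim T^{2\delta}.
\end{equation}
In particular $\int\alpha^p\lesssim T^{-2-\eps/2}$. It follows that
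\begin{equation}\label{eq:nonlin}
T^2\|r-2\rho\|_2^2+\|F-\nabla\phi^\flat\|_2^2+\big\|W^2-|\nabla\phi^\flat|^2\big\|_1+\|\rho\nabla\phi^\sharp\|_2^2\lesssim T^{-\eps/2}.
\end{equation}
Indeed, the first three functions are bounded by multiples of $\alpha^2+|\phi-\phi^\sharp|$, $T\alpha^2$ and $T^2\alpha^3$ respectively, and $p\leq3$. For the last we use H\"older's inequality and $\|\rho\|_{2p/\eps}^2\lesssim T^{-s\eps}$.

\subsection{Weak Formulation}\label{ssec:weak}
The substitution $u=e^{-\phi^\flat}w$ turns the energy form of $e^{2\phi}$ into
\[
\int\nabla w\cdot\nabla z+r\nabla w\cdot\nabla z-F\cdot\nabla(wz)+W^2wz\,\dee x,
\]
and does not change functions near $\partial B$. We now conjugate by $e^{\tau\theta\cdot x}$. Here $\theta$ is uniformly distributed on $S^{n-1}$, and $\tau$ is independent of $\theta$, with $\tau/T$ having a fixed smooth density supported in $[1,2]$. Expectation with respect to $(\theta,\tau)$ is denoted by $\EE$. With $\nabla_\tau=\nabla+\tau\theta$, the equation becomes $(P+\cV)w=0$, where
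\[
P=-\nabla_\tau\cdot\nabla_\tau,\qquad \cV=L[r,F]+W^2,\qquad L[r,F]=-\nabla_\tau\cdot r\nabla_\tau+(\dv F).
\]
Replacing $\theta$ by $-\theta$ replaces each of these operators by its adjoint. Writing $\cD=(T,\nabla)$, we have
\begin{equation}\label{eq:factor}
L[r,F]=\cD^*\mathsf A\cD,\qquad |\mathsf A|\lesssim\alpha,
\end{equation}
for a matrix-valued function $\mathsf A$.

The symbol of $P$ is $\pp(\xi)=|\xi|^2-\tau^2-2i\tau\theta\cdot\xi$. Let $G$, $M$ and $U$ be the Fourier multipliers with symbols $1/\pp$, $|\pp|^{-1/2}$ and $|\pp|/\pp$. Then $G=MUM$ and $U$ is unitary. Since $1/\pp$ is locally integrable, $M$ maps $L^2(\R^n)$ into $H^1_{\mathrm{loc}}$.

Let $\Sigma=S^{n-1}\cap\theta^\perp$, with normalised surface measure. Set $N=T^{n-2}$ and
\[
Ef(x)=\sqrt N\int_\Sigma e^{i\tau b\cdot x}f(b)\,\dee b,\qquad f\in L^2(\Sigma).
\]
Then $PE=0$. The operator $E:L^2(\Sigma)\to L^2(B)$ is bounded uniformly in $T$. To see this, apply Schur's test to $E^*\chi E$, where $\chi\geq1_B$ is a non-negative Schwartz function. Note that $E$ and $M$ are the same for $\theta$ and $-\theta$.

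\begin{lemma}\label{lem:ales}
Let $w,w'\in H^1_{\mathrm{loc}}(\R^n)$ satisfy $(P+\cV_1)w=0$ and $(P+\cV_2)^*w'=0$, where $\cV_j$ is associated with $\phi_j$. Then $\langle\cV_1w,w'\rangle=\langle w,\cV_2^*w'\rangle$.
\end{lemma}
\begin{proof}
Evaluate the two transformed energy forms on $B$ at the pair $e^{\tau\theta\cdot x}w$, $e^{-\tau\theta\cdot x}\overline{w'}$. The results are the pairings of their traces through the two Dirichlet-to-Neumann maps. These maps are symmetric and equal. Subtracting gives the identity.
\end{proof}

\subsection{Convergence in Measure}\label{ssec:measure}
For an operator $X$ between Hilbert spaces and $t>0$, let
\[
\mu_t(X)=\inf\{\|X-Y\|:\operatorname{rank}Y\leq tN\},\qquad
\|X\|_{(q)}^q=\int_0^\infty\mu_t(X)^q\,\dee t=\frac1N\Tr|X|^q .
\]
These are the generalised singular values for the trace $N^{-1}\Tr$. They satisfy \cite{fk}
\begin{gather*}
\mu_{t+t'}(X+Y)\leq\mu_t(X)+\mu_{t'}(Y),\qquad \mu_{t+t'}(XY)\leq\mu_t(X)\mu_{t'}(Y),\\
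N^{-1}|\Tr XY|\leq\int_0^\infty\mu_t(X)\mu_t(Y)\,\dee t .
\end{gather*}
We will need convergence to zero in measure with a power rate.

\begin{definition}
An operator $X$, depending on $T,\theta,\tau$, is \emph{small} if there is $c=c(n)>0$ such that, for all large $T$, we have $\mu_{T^{-c\eps}}(X)\leq T^{-c\eps}$ outside an event of probability at most $T^{-c\eps}$. It is \emph{tame} if $\EE\|X\|_{(2)}^2\lesssim T^{4\delta}$.
\end{definition}

Sums, products and adjoints of small operators are small, as are their products with uniformly bounded operators. By the inequalities of Markov and Chebyshev, $X$ is small if $\EE\|X\|_{(q)}^q\lesssim T^{-c\eps}$ for $q=1$ or $q=2$. The same inequalities show that a tame $Y$ satisfies $\mu_{T^{-c\eps/4}}(Y)\lesssim T^{2\delta+c\eps/4}$ outside an event of probability $T^{-c\eps/4}$. Hence the product of a small operator and a tame operator is small.

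We next collect the estimates which come from averaging. Fix
\[
\eta=\frac{\eps}{100n},\qquad\lambda=T^{1+\eta},\qquad\cN=\{\xi:|\pp(\xi)|\leq T^{2-\eta}\}.
\]
We write $\Pi_\cN$, $\Pi_{\leq\lambda}$ and so on for the sharp Fourier projections onto $\cN$, $\{|\xi|\leq\lambda\}$ and so on. Using the real and imaginary parts of $\pp$ as coordinates gives the first of the estimates below, and the second is immediate:
\begin{equation}\label{eq:zone}
\int_\cN\frac{\dee\xi}{|\pp(\xi)|}\lesssim NT^{-\eta},\qquad\|\cD M\Pi_{\cN^c}\|\lesssim T^{\eta/2}.
\end{equation}

\begin{lemma}\label{lem:column}
Fix $\tau$, and let $(\theta,\xi)$ be a uniformly random rotation of a fixed pair with $\xi\in\cN$. Then for $k\neq0$ and $\gamma\in\{1,5/4\}$,
\begin{equation}\label{eq:symbol}
\EE|\pp(\xi+k)|^{-\gamma}\lesssim\big(|k|(T+|k|)\big)^{-\gamma}.
\end{equation}
Consequently, for any bounded $r',F'$ supported in $B$,
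\begin{align}
\EE\|ML[r',F']E\|_{(2)}^2&\lesssim T^2\|r'\|_2^2+\|F'\|_2^2,\label{eq:hsE}\\
\EE\|ML[r',F']M\Pi_\cN\|_{(2)}^2&\lesssim T^{-\eta}\big(T^2\|r'\|_2^2+\|F'\|_2^2\big).\label{eq:hsN}
\end{align}
\end{lemma}
\begin{proof}
We have $\pp(\xi+k)=\pp(\xi)+|k|^2+2\xi\cdot k-2i\tau\theta\cdot k$. For $|k|\geq CT$, with $C$ large, this is comparable to $|k|^2$ in modulus. Suppose that $|k|\leq CT$. The vectors $\xi$ and $\tau\theta$ are almost orthogonal and have length comparable to $T$. Thus $|\pp(\xi+k)|$ is comparable to $T|k|\,|z-z_0|$, where $z_0\in\R^2$ is fixed and $z$ is the projection onto $\R^2$ of a uniformly random unit vector. The density of $z$ is proportional to $(1-|z|^2)^{(n-4)/2}$. Hence $|z-z_0|\leq t$ has probability $O(t^{3/2})$, uniformly in $z_0$, and (\ref{eq:symbol}) follows.

The Fourier transform of $L[r',F']e^{i\xi\cdot x}$ at $\xi+k$ is
\begin{equation}\label{eq:entry}
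(\xi-i\tau\theta)\cdot(\xi+k-i\tau\theta)\,\hat r'(k)+ik\cdot\hat F'(k).
\end{equation}
The coefficient of $\hat r'$ equals $\pp(\xi+k)-k\cdot(\xi+k-i\tau\theta)$. It is therefore $O(|\pp(\xi+k)|+T|k|)$ for $|k|\leq CT$, and it is clearly $O(T|k|)$ otherwise. Squaring, dividing by $|\pp(\xi+k)|$ and using (\ref{eq:symbol}), we obtain
\[
\EE\|ML[r',F']e^{i\xi\cdot x}\|_2^2\lesssim T^2\|r'\|_2^2+\|F'\|_2^2 .
\]
Integrating in $\xi$ over $\tau\Sigma$ gives (\ref{eq:hsE}). Integrating against $|\pp|^{-1}\dee\xi$ on $\cN$, and using (\ref{eq:zone}), gives (\ref{eq:hsN}).
\end{proof}

Let $b,b'$ be independent and uniform on $\Sigma$. The angle $\beta$ between them has density proportional to $\sin^{n-3}\beta$. Hence, for fixed $\tau$ and random $\theta$, the vector $k=\tau(b-b')$ has density
\begin{equation}\label{eq:density}
\varpi_\tau(k)=C_n\tau^{2-n}|k|^{-2}\Big(1-\frac{|k|^2}{4\tau^2}\Big)^{(n-4)/2},\qquad|k|<2\tau .
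\end{equation}
The average of $\varpi_\tau(k)$ over $\tau$ is $O(N^{-1}|k|^{-2})$, also when $n=3$. The kernel of $E^*gE$ is $N\hat g(\tau(b-b'))$. Therefore, as in \cite[Lemma 2.10]{cjlt2},
\begin{equation}\label{eq:onshell}
\EE\|E^*gE\|_{(2)}^2\lesssim\int_{|k|\leq4T}|\hat g(k)|^2|k|^{-2}\,\dee k
\end{equation}
for compactly supported distributions $g$. Finally, for functions $g$ supported in $B$,
\begin{equation}\label{eq:schatten}
\|gE\|_{(q)}\lesssim\|g\|_q,\quad 2\leq q\leq\infty,\qquad\|E^*gE\|_{(1)}\leq\|g\|_1 .
\end{equation}
The case $q=2$ is a direct computation, and it implies the last bound. The case $q=\infty$ was noted above, and the rest follows by interpolation.

\subsection{Approximation of the Response}\label{ssec:response}
Set $\cK=M\cV M$ and $S=M\cV E$. Let $L^\flat=L[2\rho,\nabla\phi^\flat]$ and $S^\flat=ML^\flat E$.

\begin{lemma}\label{lem:small}
The following hold.
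\begin{enumerate}[(i)]
\item $\cK\Pi_{\leq\lambda}$ and $\Pi_{\leq\lambda}\cK$ are small.
\item $S^\flat$ is tame, while $S-S^\flat$ and $\Pi_{>\lambda}S^\flat$ are small.
\item Let $\Pi_h=\Pi_{>CT}$ with $C$ large, and $\cK_h=\Pi_h\cK\Pi_h$. Then $\cK_h$ and $(1+\cK_hU)^{-1}$ are uniformly bounded.
\end{enumerate}
\end{lemma}
\begin{proof}
The set where $\alpha>T^{-\eps/12}$ has measure $O(T^{-2-\eps/4})$. Splitting $\alpha$ accordingly, we write $\alpha\Pi_{\leq\lambda}$ as the sum of an operator of norm at most $T^{-\eps/12}$ and an operator $Y$ with $\|Y\|_{(2)}^2\lesssim T^{n\eta-\eps/4}$. Hence
\begin{equation}\label{eq:alpha}
T^\eta\alpha\Pi_{\leq\lambda}\ \text{ is small.}
\end{equation}
We deduce that $WM$ is small. Indeed $\|WM\Pi_\cN\|_{(2)}^2\lesssim T^{2\delta-\eta}$ by (\ref{eq:zone}). The part with frequencies in $\cN^c\cap\{|\xi|\leq\lambda\}$ is small by (\ref{eq:zone}), (\ref{eq:alpha}) and $W\lesssim T\alpha$. Lastly, $\|WM\Pi_{>\lambda}\|\lesssim T^{-\eta}$.

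(i) Write $L=L[r,F]$. The operator $MW^2M$ is small. By (\ref{eq:hsN}) and its analogue for $-\theta$, so are $MLM\Pi_\cN$ and $\Pi_\cN MLM$. By (\ref{eq:factor}),
\[
\Pi_{\cN^c}MLM\Pi_{\cN^c}\Pi_{\leq\lambda}=(\cD M\Pi_{\cN^c})^*(\mathsf A\Pi_{\leq\lambda})(\cD M\Pi_{\cN^c}),
\]
which is small by (\ref{eq:zone}) and (\ref{eq:alpha}). Thus $\cK\Pi_{\leq\lambda}$ is small. Replacing $\theta$ by $-\theta$ and taking adjoints gives the other assertion.

(ii) By (\ref{eq:hsE}) and (\ref{eq:basic}), $S^\flat$ is tame. We have
\[
S-S^\flat=ML[r-2\rho,F-\nabla\phi^\flat]E+(WM)^*(WE).
\]
The first term is small by (\ref{eq:hsE}) and (\ref{eq:nonlin}). The second is the product of a small and a tame operator. Since $|\hat\rho|+T^{-1}|\widehat{\nabla\phi^\flat}|\lesssim|\hat\phi|$, formula (\ref{eq:entry}) gives
\[
\|\Pi_{>\lambda}S^\flat\|_{(2)}^2\lesssim T^2\int_{|k|>\lambda/2}|\hat\phi|^2\,\dee k\lesssim T^2\lambda^{-2s}=T^{2\delta-2s\eta}.
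\]

(iii) Let $z$ lie in the range of $\Pi_h$ and let $w=Mz$. Then $\|\nabla w\|_2$ is comparable to $\|z\|_2$, and $T\|w\|_2\leq C^{-1}\|\nabla w\|_2$. This shows that $\cK_h$ is bounded. Since $a$ is bounded below and $|F|\lesssim T$, for $C$ large we also have
\[
\operatorname{Re}\langle(U^*+\cK_h)z,z\rangle=\operatorname{Re}\langle(P+\cV)w,w\rangle\gtrsim\|z\|_2^2 .
\]
On the orthogonal complement of the range of $\Pi_h$, the operator $U^*+\cK_h$ equals $U^*$. Hence $1+\cK_hU=(U^*+\cK_h)U$ has a uniformly bounded inverse.
\end{proof}

We can now describe the response of the medium. Define
\begin{equation}\label{eq:Z}
v=\Delta\phi^\sharp,\qquad q=v+|\nabla\phi^\sharp|^2,\qquad Z=E^*(q-vGv)E .
\end{equation}
Replacing $\theta$ by $-\theta$ replaces $Z$ by $Z^*$.

\begin{proposition}\label{prop:response}
There is a small operator $X$ on $L^2(\Sigma)$ with the following property. Outside an event of probability $T^{-c\eps}$, there is a subspace of codimension at most $T^{-c\eps}N$ such that each $f$ in it gives a solution $w\in H^1_{\mathrm{loc}}$ of $(P+\cV)w=0$ with
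\[
w=Ef-MUy,\qquad y=M\cV w\in L^2,\qquad E^*\cV w=(Z+X)f .
\]
\end{proposition}
\begin{proof}
If $(1+\cK U)y=Sf$ and $w=Ef-MUy$, then $M\cV w=y$ and $Pw=-\cV w$. By Lemma \ref{lem:small}(i), $\cK-\cK_h$ is small. Outside an event of probability $T^{-c\eps}$ we may therefore write
\[
(\cK-\cK_h)U=\cK_0+\cK_1,\qquad\|\cK_0\|\leq T^{-c\eps},\quad\operatorname{rank}\cK_1\leq T^{-c\eps}N .
\]
By Lemma \ref{lem:small}(iii), $R=(1+\cK_hU+\cK_0)^{-1}$ is uniformly bounded. We take the subspace to be the kernel of $\cK_1RS$. On it $y=RSf$ solves the equation, and
\[
E^*\cV w=\big(E^*\cV E-(E^*\cV M)URS\big)f .
\]
It remains to show that the operator in brackets differs from $Z$ by a small operator. We write $\equiv$ for equality up to small operators.

By parts (i) and (ii) of Lemma \ref{lem:small},
\[
\cK_hUS=\Pi_h(\cK\Pi_{\leq\lambda})\Pi_hUS+\cK_hU\Pi_{>\lambda}S\equiv0 .
\]
Hence $RS=S-R(\cK_hU+\cK_0)S\equiv S^\flat$. Part (ii) for $-\theta$ gives $E^*\cV M\equiv E^*L^\flat M$, and the latter operator is tame. Therefore
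\[
(E^*\cV M)URS\equiv E^*L^\flat GL^\flat E .
\]
All coefficients on the right are smooth. The product rule gives
\[
L^\flat=v+P\rho+\rho P,\qquad\rho P\rho=|\nabla\rho|^2+\tfrac12(P\rho^2+\rho^2P).
\]
Since $PE=0$ and $E^*P=0$, it follows that
\[
E^*L^\flat GL^\flat E=E^*\big(vGv+2\rho v+|\nabla\rho|^2\big)E .
\]
When $\xi$ and $\xi+k$ are both zeros of $\pp$, the coefficient of $\hat r'$ in (\ref{eq:entry}) is $-|k|^2/2$. By (\ref{eq:nonlin}), (\ref{eq:onshell}) and (\ref{eq:schatten}), we thus have
\[
E^*\cV E=E^*\big(\tfrac12\Delta r+\dv F+W^2\big)E\equiv E^*\big(v+|\nabla\phi^\flat|^2\big)E .
\]
Finally,
\[
v+|\nabla\phi^\flat|^2-2\rho v-|\nabla\rho|^2=q-2\dv(\rho\nabla\phi^\sharp),
\]
and $E^*\dv(\rho\nabla\phi^\sharp)E$ is small by (\ref{eq:nonlin}) and (\ref{eq:onshell}).
\end{proof}

\section{The Inverse Problem}\label{sec:inverse}
We now use the equality of the data. Let $q_j$ and $Z_j$ be given by (\ref{eq:Z}) for $\phi_j$, and set
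\[
\psi=\phi_1-\phi_2,\qquad\Phi=\phi_1+\phi_2 .
\]
In subsection \ref{ssec:trace} we show that $Z_1-Z_2$ is negligible when tested at low frequency. In subsection \ref{ssec:quad} we evaluate these tests and estimate their quadratic part. The regularity of $\psi$, and then the main results, are deduced in subsection \ref{ssec:unique}.

\subsection{Traces Determined by the Data}\label{ssec:trace}
\begin{lemma}\label{lem:diff}
The operator $Z_1-Z_2$ is small.
\end{lemma}
\begin{proof}
Apply Proposition \ref{prop:response} to $(\phi_1,\theta)$ and to $(\phi_2,-\theta)$. For $f$ and $f'$ in the respective subspaces we obtain solutions
\[
w=Ef-MUy,\quad y=M\cV_1w,\qquad w'=Ef'-MU^*y',\quad y'=M\cV_2^*w' .
\]
Insert the formula for $w'$ on the left of the identity in Lemma \ref{lem:ales}, and the formula for $w$ on the right. The terms $\langle Uy,y'\rangle$ cancel, leaving $\langle E^*\cV_1w,f'\rangle=\langle f,E^*\cV_2^*w'\rangle$. Thus $Z_1-Z_2$ differs by a small operator from one whose form vanishes on the product of the two subspaces. Such an operator has rank at most $2T^{-c\eps}N$.
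\end{proof}

Let $1\leq K\leq T^{1/(100n)}$, and let $h$ be a Schwartz function with $\|h\|_1\lesssim1$ and $\hat h$ supported in $\{|k|\leq K\}$. Define an operator $J$ on $L^2(\Sigma)$ by the kernel
\[
J(b',b)=(2\pi)^{-n}\frac{\hat h(-k)}{\varpi_\tau(k)},\qquad k=\tau(b-b').
\]
By (\ref{eq:density}), this kernel is $O(NK^2)$ and is supported where $|b-b'|\leq K/T$. Hence
\begin{equation}\label{eq:schur}
\sup_b\int_\Sigma|J(b',b)|\,\dee b'+\sup_{b'}\int_\Sigma|J(b',b)|\,\dee b\lesssim K^n,
\end{equation}
and so $\|J\|\lesssim K^n$. Moreover $J=E^*gE$ with $\hat g=(2\pi)^{-n}\hat h/(N\varpi_\tau)$. The symbol $1/(N\varpi_\tau)$ is $|k|^2$ times a smooth function of $k/\tau$, so $\|J\|_{(1)}\leq\|g\|_1\lesssim K^2$.

\begin{proposition}\label{prop:trace}
There is $c_1=c\eps^2\leq1/(100n^2)$ such that
\[
N^{-1}\,\EE\big|\Tr J(Z_1-Z_2)\big|\lesssim K^nT^{-c_1}.
\]
\end{proposition}
\begin{proof}
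Let $c$ be the constant in the definition of smallness for $Z_1-Z_2$, and let $\kappa=c\eps^2/6$. We first claim that $Z_1-Z_2=Y_1+Y_2+Y_3$, where
\begin{equation}\label{eq:ui}
\EE\|Y_1\|_{(2)}^2\lesssim T^{4\delta},\qquad\|Y_2\|_{(p/2)}\lesssim T^{4\delta+\kappa},\qquad\EE\|Y_3\|_{(1)}\lesssim T^{4\delta-\kappa/4}.
\end{equation}
It suffices to decompose each $Z_j$. The term $E^*vE$ is of the first type by (\ref{eq:onshell}). The term $E^*|\nabla\phi^\sharp|^2E$ is of the second type by (\ref{eq:schatten}). We write the remaining term as $(MvE)^*U(MvE)$, and split it using the projection $\Pi$ onto $\{|\pp|\leq T^{2-\kappa}\}$, which commutes with $U$.

We have $vE=\dv(\nabla\phi^\sharp E)-\nabla\phi^\sharp\cdot\nabla E$, and $\partial_lE$ is the composition of $E$ with multiplication by $i\tau b_l$. Since $\|\cD M(1-\Pi)\|\lesssim T^{\kappa/2}$, it follows from (\ref{eq:schatten}) that $\|(1-\Pi)MvE\|_{(p)}\lesssim T^{2\delta+\kappa/2}$. This part is therefore of the second type. On the support of $\Pi$ we have $|\pp|^{-1}\leq T^{(2-\kappa)/4}|\pp|^{-5/4}$, so (\ref{eq:symbol}) gives
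\[
\EE\|\Pi MvE\|_{(2)}^2\lesssim T^{(2-\kappa)/4}\int_{|k|\lesssim T}\frac{|\hat v(k)|^2}{(T|k|)^{5/4}}\,\dee k\lesssim T^{-\kappa/4}\|\nabla\phi^\sharp\|_2^2 .
\]
This part is of the third type, and the claim follows.

Let $\mathbb P$ be the law of $(\theta,\tau)$, and consider the measure $\dee\nu=K^{-n}\mu_t(J)\,\dee t\,\dee\mathbb P$. Its density with respect to $\dee t\,\dee\mathbb P$ is bounded, and so is the integral of this density in $t$. By Lemma \ref{lem:diff}, the set $\mathcal X$ on which $\mu_t(Z_1-Z_2)>T^{-c\eps}$ therefore satisfies $\nu(\mathcal X)\lesssim T^{-c\eps}$. On $\mathcal X$ we bound $\mu_t(Z_1-Z_2)$ by $\sum_i\mu_{t/3}(Y_i)$, and apply H\"older's inequality and (\ref{eq:ui}). Since $1-2/p\geq\eps/3$, we obtain
\[
\int\mu_t(Z_1-Z_2)\,\dee\nu\lesssim T^{-c\eps}+T^{2\delta-c\eps/2}+T^{4\delta+\kappa-c\eps^2/3}+T^{4\delta-\kappa/4}.
\]
If $\delta\leq\kappa/32$, the right-hand side is $O(T^{-\kappa/8})$. The trace inequality of subsection \ref{ssec:measure} completes the proof.
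\end{proof}

\subsection{The Quadratic Term}\label{ssec:quad}
For $k\neq0$ let $\Gamma$ be a uniformly random two-dimensional subspace of $k^\perp$, independent of $\tau$. Write $\zeta_\Gamma$ for the orthogonal projection of $\zeta\in\R^n$ onto $\Gamma$. Let $\omega(\zeta)$ be a fixed smooth function of $T^{-3/4}\zeta$ with values in $[0,1]$, equal to $0$ for $|\zeta|\leq T^{3/4}$ and to $1$ for $|\zeta|\geq2T^{3/4}$. Define
\begin{gather*}
m(\zeta,k)=\omega(\zeta)\,\mathrm{Prob}\big(|\zeta|^2>2\tau|\zeta_\Gamma|\big),\\
\cM_h(f,g)=(2\pi)^{-2n}\iint\hat h(-k)\,m(\zeta,k)\,\widehat{\nabla f}(\zeta)\cdot\widehat{\nabla g}(k-\zeta)\,\dee\zeta\,\dee k .
\end{gather*}

\begin{proposition}\label{prop:identity}
For $K$ and $h$ as above,
\[
\Big|\int(q_1-q_2)h\,\dee x-\cM_h(\phi_1^\sharp,\phi_1^\sharp)+\cM_h(\phi_2^\sharp,\phi_2^\sharp)\Big|\lesssim K^nT^{-c_1}.
\]
\end{proposition}
\begin{proof}
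By Proposition \ref{prop:trace}, it is enough to evaluate $N^{-1}\EE\Tr JZ$ for one conductivity. With $k=\tau(b-b')$, the kernel of $Z/N$ is
\[
\hat q(k)-(2\pi)^{-n}\int\frac{\hat v(\zeta)\hat v(k-\zeta)}{\pp(\tau b'+\zeta)}\,\dee\zeta .
\]
By the definition of $J$, the first term contributes exactly $\int qh$.

For the second term, note that $\tau b'+\zeta=\tau b-(k-\zeta)$. We bound the numerator by $|\hat v(\zeta)|^2+|\hat v(k-\zeta)|^2$, and use (\ref{eq:schur}) and (\ref{eq:symbol}). This shows that all the integrals converge absolutely. It also shows that inserting the factor $\omega(\zeta)$ changes the result by at most a multiple of
\[
K^n\int_{|\zeta|\leq3T^{3/4}}\frac{|\hat v(\zeta)|^2}{T|\zeta|}\,\dee\zeta\lesssim K^nT^{4\delta-1/4}.
\]

We now condition on $\tau$ and $k$. Write $\tau b'=\tau'e-k/2$, where $e=(b+b')/|b+b'|$ and $\tau'=(\tau^2-|k|^2/4)^{1/2}$. By orthogonal invariance, $(\theta,e)$ is a uniformly random orthonormal pair in $k^\perp$. Let $\Gamma$ be its span, and put $A=\zeta\cdot(\zeta-k)$ and $d=|\zeta_\Gamma|$. On the support of $\omega$ we have $A=|\zeta|^2(1+O(K/|\zeta|))>0$. Since
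\[
\pp(\tau b'+\zeta)=A+2\tau'e\cdot\zeta-2i\tau\theta\cdot\zeta,
\]
the mean of $1/\pp(\tau b'+\zeta)$ over rotations of $(\theta,e)$ within $\Gamma$ is, for almost every $\zeta$,
\[
\frac1{2\pi i}\oint_{|z|=1}\frac{\dee z}{d(\tau'-\tau)z^2+Az+d(\tau'+\tau)}=\frac{1_{\{A>2\tau'd\}}}{\sqrt{A^2+d^2|k|^2}} .
\]
To check this, observe that the denominator has discriminant $A^2+d^2|k|^2$, and that its roots are real with product of modulus greater than one. Thus at most one root lies in the unit disc. There is one exactly when the values $2\tau'd\pm A$ at $z=\pm1$ have opposite signs, and its residue is as stated.

The density of $\tau/T$ is bounded. Hence, for fixed $\Gamma$, the events $\{A>2\tau'd\}$ and $\{|\zeta|^2>2\tau d\}$ differ with probability $O(K/|\zeta|)$. Furthermore,
\[
\frac{\hat v(\zeta)\hat v(k-\zeta)}{\sqrt{A^2+d^2|k|^2}}=\big(1+O(K/|\zeta|)\big)\,\widehat{\nabla\phi^\sharp}(\zeta)\cdot\widehat{\nabla\phi^\sharp}(k-\zeta).
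\]
The second term therefore contributes $-\cM_h(\phi^\sharp,\phi^\sharp)$, with a further error of order $K^{n+1}T^{-3/4}\|\nabla\phi^\sharp\|_2^2$. Both errors are $O(K^nT^{-c_1})$.
\end{proof}

The quadratic terms in Proposition \ref{prop:identity} may grow with $T$. The next lemma shows that they nevertheless behave like $L^1$ functions, with no loss of a power of $K$. We write $P_K$ for a smooth Littlewood--Paley projection onto $K/4\leq|k|\leq K$.

\begin{lemma}\label{lem:L1}
Let $h=P_Kh_0$, where $|h_0|\leq1$ and $h_0$ is supported in $B$. Then
\[
|\cM_h(f,g)|\lesssim(\log T)\,\|\nabla f\|_2\|\nabla g\|_2 .
\]
\end{lemma}
\begin{proof}
Define the symbol
\[
\mathsf b(x,\zeta)=(2\pi)^{-n}\int e^{ik\cdot x}\,m(\zeta,k)\hat h(k)\,\dee k .
\]
Since $m$ is even in $k$, we have $\cM_h(f,g)=\int\nabla g\cdot\mathsf b(x,D)\nabla f\,\dee x$. The Calder\'on--Vaillancourt theorem \cite{cv} bounds the $L^2$ norm of a pseudodifferential operator by the supremum norms of finitely many derivatives of its symbol. After a dilation by $K$, it therefore suffices to prove that
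\begin{equation}\label{eq:cv}
|\partial_x^\beta\partial_\zeta^{\beta'}\mathsf b|\lesssim_{\beta,\beta'}(\log T)\,K^{|\beta|-|\beta'|}.
\end{equation}
Let $\chi$ be the distribution function of $\tau/T$. It is smooth, vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Then $m(\zeta,k)$ is $\omega(\zeta)$ times the mean over $\Gamma$ of $\chi(|\zeta|^2/(2T|\zeta_\Gamma|))$.

Suppose first that $\beta'\neq0$. On the support of $\omega$, and where $\chi$ is not locally constant, we have $|\zeta_\Gamma|\gtrsim T^{1/2}$. Hence $|\partial_\zeta^{\beta'}m|\lesssim T^{-|\beta'|/2}$. As $\|\hat h\|_1\lesssim K^n$ and $K\leq T^{1/(100n)}$, this gives (\ref{eq:cv}).

Now suppose that $\beta'=0$, and fix $\zeta$ with $|\zeta|\geq T^{3/4}$. Let $k'$ be the component of $k$ orthogonal to $\zeta$, and let $\vartheta=|\zeta|/(2T)$. Then $|\zeta_\Gamma|=\varrho|\zeta||k'|/|k|$, where $\varrho\in(0,1]$ is a random variable whose law depends only on $n$. Thus
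\[
m(\zeta,k)=\omega(\zeta)\,\Upsilon\big(\vartheta|k|/|k'|\big),
\]
where $\Upsilon(t)$ is the mean of $\chi(t/\varrho)$. The function $\Upsilon$ equals $1$ for $t\geq2$, and $|t^j\Upsilon^{(j)}(t)|\leq C_j$ for all $j$. We split the symbol of $m(\zeta,D)P_K$ smoothly into one piece with $|k'|\leq\vartheta K/8$, on which $\Upsilon=1$, and $O(\log T)$ pieces with $|k'|$ comparable to a dyadic number $\ell\lesssim K$. Each piece is a bump function adapted to a box, whose side in the direction of $\zeta$ is $K$ and whose other sides are $\min\{\vartheta,1\}K$ or $\ell$. Each piece therefore has an inverse Fourier transform which is bounded in $L^1$. Hence $|\mathsf b|\lesssim\log T$, and Bernstein's inequality gives the bounds on the derivatives in $x$.
\end{proof}

\subsection{Regularity and Uniqueness}\label{ssec:unique}
\begin{proposition}\label{prop:gain}
The function $\psi$ belongs to $H^{1+\eps/8}(\R^n)$.
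\end{proposition}
\begin{proof}
For large $K$ choose $T=K^{n/c_1}$, and let $h$ be as in Lemma \ref{lem:L1}. Proposition \ref{prop:identity}, Lemma \ref{lem:L1} and (\ref{eq:basic}) give
\[
\Big|\int h\,\Delta(\phi_1^\sharp-\phi_2^\sharp)\,\dee x\Big|\lesssim T^{4\delta}\log T+1\lesssim K^{1/4},
\]
provided that $\delta\leq c_1/(20n)$. Removing the mollification costs $O(K^2T^{-2s})$. Taking the supremum over $h_0$, we find that $\|P_K\Delta\psi\|_{L^1(B)}\lesssim K^{1/4}$. Since $\psi$ is compactly supported in $B$, the $L^1$ norm outside $B$ decays faster than any power of $K$. Hence
\[
\|P_K\psi\|_1\lesssim K^{-7/4},\qquad\|P_K\psi\|_p\lesssim K^{-s},
\]
where the second bound follows from (\ref{eq:nik}). We interpolate to $L^2$, where the weight of the first bound is $\eps/(2p-2)\geq\eps/4$. This gives
\[
\|P_K\psi\|_2\lesssim K^{-1-3\eps/16+\delta},
\]
and the result follows since $\delta<\eps/16$.
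\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a Schwartz function $h$ with compactly supported Fourier transform, and let $T\to\infty$ in Proposition \ref{prop:identity}. Write $\psi^\sharp$ and $\Phi^\sharp$ for the mollifications at scale $T^{-2}$. We have
\[
\cM_h(\phi_1^\sharp,\phi_1^\sharp)-\cM_h(\phi_2^\sharp,\phi_2^\sharp)=\cM_h(\psi^\sharp,\phi_1^\sharp)+\cM_h(\phi_2^\sharp,\psi^\sharp).
\]
Only frequencies greater than $T^{3/4}/2$ occur in these expressions, and $0\leq m\leq1$. By the Cauchy--Schwarz inequality and Proposition \ref{prop:gain}, they are $O(T^{2\delta-3\eps/32})$, which tends to zero. Next,
\[
q_1-q_2=\Delta\psi^\sharp+\nabla\psi^\sharp\cdot\nabla\Phi^\sharp .
\]
Here $h\nabla\psi^\sharp\to h\nabla\psi$ in $H^{\eps/8}$, and $\nabla\Phi^\sharp\to\nabla\Phi$ in $H^{-\eps/8}$. We conclude that
\begin{equation}\label{eq:drift}
\int\nabla\psi\cdot\nabla h\,\dee x=\langle\nabla\Phi,h\nabla\psi\rangle .
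\end{equation}
By density this holds for all Schwartz functions $h$.

We wish to use less regular test functions. Suppose that $\|h\|_\infty\lesssim1$ and $\|h(\cdot+y)-h\|_2\lesssim|y|^s$. Then $\|h(\cdot+y)-h\|_{2p/\eps}\lesssim|y|^{s\eps/p}$. Let $p'$ be the exponent conjugate to $p$, so that $1/p'=1/2+\eps/(2p)$. Since $\nabla\psi\in H^{\eps/8}$ has compact support and $s/p\geq1/8$, H\"older's inequality gives
\[
\|(h\nabla\psi)(\cdot+y)-h\nabla\psi\|_{p'}\lesssim|y|^{\eps/8},\qquad|y|\leq1 .
\]
As $\|P_K\nabla\Phi\|_p\lesssim K^\delta$, it follows that
\begin{equation}\label{eq:tail}
|\langle P_K\nabla\Phi,h\nabla\psi\rangle|\lesssim K^{\delta-\eps/8}.
\end{equation}
The Littlewood--Paley expansion of the right-hand side of (\ref{eq:drift}) thus converges absolutely, and uniformly over such $h$. Mollifying $h$ and using dominated convergence, we see that (\ref{eq:drift}) holds for all compactly supported $h\in H^1\cap L^\infty$.

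Let $\Phi_K$ be the sum of the Littlewood--Paley pieces of $\Phi$ up to frequency $K$, and take $h=e^{\Phi_K}\psi$. The functions $\Phi_K$ are uniformly bounded and satisfy (\ref{eq:nik}) uniformly, so these $h$ satisfy the bounds above uniformly in $K$. By (\ref{eq:drift}) and (\ref{eq:tail}),
\[
\int e^{\Phi_K}|\nabla\psi|^2\,\dee x=\langle\nabla(\Phi-\Phi_K),h\nabla\psi\rangle=O(K^{\delta-\eps/8}).
\]
Letting $K\to\infty$ gives $\nabla\psi=0$. Since $\psi$ has compact support, $\psi=0$, and so $\sigma_1=\sigma_2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:iff}]
The case $p>2$ is Theorem \ref{thm:main}. Suppose that $s<1$ and $sp<2$, as is always the case when $p\leq2$. Choose $r\in[1,2)$ with $r>sp$. By \cite[Theorem 1.1]{cjlt3} there are two distinct conductivities in $W^{1,r}(\Omega)$, equal to $1$ outside a ball compactly contained in $\Omega$, with the same Dirichlet-to-Neumann map. Extend them by $1$. Since they are bounded, they satisfy $\|\sigma(\cdot+y)-\sigma\|_p\lesssim|y|^{\min\{1,r/p\}}$. They therefore belong to $W^{s,p}(\Omega)$.
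\end{proof}

\section{Conclusions}\label{sec:conc}
We have established the following:
\begin{itemize}
\item In every dimension $n\geq3$, uniqueness in the Calder\'on problem holds with fewer than one derivative in $L^p$ precisely when $p>2$. No continuity of the conductivity is needed.
\item Let $s_*(p)$ be the infimum of those $s$ for which uniqueness holds in $W^{s,p}$. Then $2/p\leq s_*(p)\leq1-c_n(p-2)^2$ for $2<p\leq3$.
\end{itemize}
Some questions remain open:
\begin{itemize}
\item Is $s_*(p)=2/p$ for $p$ close to $2$? The square in our bound arises in Proposition \ref{prop:trace}, where both the proportion of exceptional modes and the uniform integrability exponent degenerate as $p\to2$.
\item Can the constant $c_n$ be chosen independently of the dimension?
\item Does a logarithmic stability estimate hold in the same classes?
\end{itemize}

\end{document}
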